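# The fundamental solution is the worst singularity: endpoint integrability of m-subharmonic and (n−1)-plurisubharmonic functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every m-subharmonic function in ℂⁿ, m < n, lies locally in weak $L^{nm/(n-m)}$. This is the endpoint of Błocki's integrability conjecture, whose open range was recently settled by Pang, Sun, Wang and Zhou. It gives the volume–capacity inequality with the critical exponent. We prove the corresponding sharp estimate for ℓ-plurisubharmonic functions, and for every unitarily invariant convex cone whose fundamental solution has order at least n−1. In particular, (n−1)-plurisubharmonic functions and the admissible functions of all nonlinear form-type k-Hessian equations lie in weak $L^{n/(n-2)}$.

## 1. Introduction

Let n ≥ 2. A *cone* means a closed convex cone Γ of Hermitian n×n matrices that is invariant under unitary conjugation and satisfies
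$$\{A\ge0\}\subset\Gamma\subset\{\operatorname{tr}A\ge0\}.$$
Its dual is $\Gamma^*=\{F:\operatorname{tr}(FA)\ge0\text{ for all }A\in\Gamma\}$. Write $Hu$ for the complex Hessian. A locally integrable subharmonic function u is *Γ-subharmonic* if $\operatorname{tr}(F\,Hu)\ge0$ as a distribution for every $F\in\Gamma^*$. For smooth u this says $Hu\in\Gamma$.

Let $P_e$ be the orthogonal projection onto the complex line through a unit vector e. Put
$$g=\max\{t: I-(t+1)P_e\in\Gamma\},\qquad \gamma=2g,\qquad q=\frac{2n}{\gamma}.$$
We assume g > 0; always g ≤ n−1. The *fundamental solution* of Γ is $\Phi=-|z|^{-\gamma}$, and γ+2 is the Riesz characteristic of Harvey and Lawson [HL]. The function Φ lies in weak $L^q$ but not in $L^q_{loc}$. We ask whether any Γ-subharmonic function can be more singular than Φ, as measured by the volume of its sublevel sets.

Let $\sigma_k$ denote the elementary symmetric polynomials. There are two main families of examples.

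**Hessian cones.** For 1 ≤ m < ℓ ≤ n, let $\Gamma_{m,\ell}$ consist of the Hermitian forms whose restriction to every complex ℓ-plane satisfies $\sigma_1,\dots,\sigma_m\ge0$. Equivalently, the ℓ smallest eigenvalues satisfy these inequalities. Here g = (ℓ−m)/m. The case ℓ = n gives the m-subharmonic functions. The case m = 1 gives the ℓ-plurisubharmonic functions.

**Form-type cones.** For n ≥ 3 and 2 ≤ k ≤ n, require $(\operatorname{tr}A)I-A$ to satisfy $\sigma_1,\dots,\sigma_k\ge0$. These are the cones of the form-type k-Hessian equations, whose fundamental solutions and Green functions were studied by Li [Li]. For $A=I-(t+1)P_e$, the matrix $(\operatorname{tr}A)I-A$ has eigenvalues $n-2-t$, repeated n−1 times, and $n-1$. So g = n−2. (The other radial solution listed in [Li] for 1 < k < n has order greater than 2n−2 and is not subharmonic.) The case k = n gives the (n−1)-plurisubharmonic functions.

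### Previous results

Błocki [B] proved that m-subharmonic functions lie in $L^p_{loc}$ for p < n/(n−m), and conjectured the range p < nm/(n−m). Dinew and Kołodziej [DK] proved this for functions with compact singularities, and Åhag and Czyż [AC] for the Cegrell class. Pang, Sun, Wang and Zhou [PSWZ] recently proved the conjecture in full, also on Hermitian manifolds. These results exclude the critical exponent. The volume–capacity inequalities of [DK] and [PSWZ] likewise require an exponent strictly below n/(n−m).

For real k-convex functions the sharp theory is due to Trudinger and Wang [TW] and Labutin [La]. It uses Harnack inequalities for solutions, which fail in the complex case.

For a general complex cone, the growth bound $\Delta u(B(x,r))\le Cr^{2n-2-\gamma}$ and Adams' theorem on Riesz potentials [A] give $L^p_{loc}$ for p < (γ+2)/γ. For the form-type cones this is p < (n−1)/(n−2). We know of no sharp result for them in the literature.

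### New results

Write $B_R=B(0,R)$.

**Theorem 1.** *Suppose that either*

*(a) $\Gamma=\Gamma_{m,\ell}$ with 1 ≤ m < ℓ ≤ n, or*

*(b) Γ is any cone with γ ≥ n−1.*

*Then there is $C=C(n,\Gamma)$ such that every Γ-subharmonic u ≤ 0 on $B_2$ satisfies*
$$\big|\{z\in B_1:u(z)<-t\}\big|\le C\left(\frac{\|u\|_{L^1(B_2)}}{t}\right)^{2n/\gamma}\qquad\text{for all }t>0 .$$

Equivalently, the decreasing rearrangement of |u| on $B_1$ is at most $C\|u\|_{L^1(B_2)}$ times that of |Φ|. So the conclusion cannot be improved in any rearrangement-invariant space. Part (b) covers all the form-type cones, because 2n−4 ≥ n−1 for n ≥ 3.

| Class | Optimal local space |
|---|---|
| m-subharmonic, m < n | $L^{nm/(n-m),\infty}$ |
| ℓ-plurisubharmonic, ℓ ≥ 2 | $L^{n/(\ell-1),\infty}$ |
| form-type k-admissible, 2 ≤ k ≤ n, n ≥ 3 | $L^{n/(n-2),\infty}$ |

Let $\beta=dd^c|z|^2$. The capacity $\operatorname{Cap}_m(E,\Omega)$ is the supremum of $\int_E(dd^cv)^m\wedge\beta^{n-m}$ over m-subharmonic v on Ω with −1 ≤ v ≤ 0.

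**Corollary 2.** *For 1 ≤ m < n, every bounded domain Ω and every Borel set E ⊂ Ω,*
$$|E|\le C(n,m)\operatorname{Cap}_m(E,\Omega)^{n/(n-m)}.$$

The proof also gives the optimal range of gradient integrability.

**Corollary 3.** *If 2 ≤ m < n, every m-subharmonic function lies in $W^{1,p}_{loc}$ for all p < 2.*

The function $\log|z_1|$ shows that p = 2 fails.

### Method

A stopping-time argument reduces Theorem 1 to a packing estimate for balls on which the averages of u drop (§3). In case (b), an explicit nonlinear superposition of fundamental solutions proves that estimate (§4).

Case (a) has three ingredients.

1. Wherever the averages drop, a mollification of u has Hessian strictly inside the cone (§5).
2. The Hessian mass of a mollification at scale r is $O(r^{-\varepsilon})$ (§6).
3. Replacing $(-u)^{-1/\gamma}$ by its least L-Lipschitz majorant preserves Γ-subharmonicity (§7).

The third ingredient turns the loss $r^{-\varepsilon}$ into a loss that depends only on the number and strength of the singularities, and not on their scale. This is what reaches the endpoint (§8). The argument does not use [PSWZ].

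We work with the flat metric. Whether Theorem 1 holds for every cone with γ < n−1 remains open.

## 2. Preliminaries

We identify Hermitian matrices with real symmetric operators on $\mathbb R^{2n}$ that commute with the complex structure J. For real symmetric B put $B^h=\frac12(B-JBJ)$. Then
$$Hu=\tfrac12(D^2u)^h,\qquad (e\otimes e)^h=\tfrac12P_e,\qquad Hf(|z|^2)=f'I+f''zz^*.$$
All traces are complex traces. Every $F\in\Gamma^*$ is positive semidefinite.

Fix a smooth radial probability density χ that is supported in $\overline B_1$ and positive on $B_1$. Write $u_r=u*\chi_r$ for the mollification at scale r. Mollification and $L^1_{loc}$ limits preserve Γ-subharmonicity.

A locally semiconvex function is Γ-subharmonic as soon as its pointwise complex Hessian lies in Γ almost everywhere. This holds because the singular part of its distributional Hessian is nonnegative. It follows that the maximum of two locally semiconvex Γ-subharmonic functions is Γ-subharmonic.

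For subharmonic u ≤ 0, write w = −u and μ = Δu. Let $a(x,r)=a_u(x,r)$ be the average of w over B(x,r). It is nonincreasing in r, and
$$a(x,r)\le4^na(y,2r)\le4^nw(y)\qquad\text{if }|x-y|\le r.\tag{2.1}$$
The spherical mean of w at radius t has derivative $-c_nt^{1-2n}\mu(B(x,t))$. Integrating gives, for M ≥ 2,
$$\begin{aligned}a(x,r)-a(x,2r)&\ge c\,r^{2-2n}\mu(B(x,r)),\\ a(x,r)-a(x,Mr)&\le Cr^{2-2n}\mu(B(x,Mr)).\end{aligned}\tag{2.2}$$

Put κ = g/(n−1) and $F_e=\kappa I+(1-\kappa)P_e$. Then $\operatorname{tr}F_e=g+1$.

**Lemma 4.** *We have $F_e\in\Gamma^*$. Let u and h be smooth near the closure of a bounded open set D, with u Γ-subharmonic. Suppose that at each point of D there is an e with $\operatorname{tr}(F_eHh)\ge0$. If −u ≥ h on ∂D, then −u ≥ h on D.*

*Proof.* Average A ∈ Γ over the unitary maps fixing e. This gives $xP_e+y(I-P_e)\in\Gamma$ with $\operatorname{tr}(F_eA)=x+gy$. If y > 0, then x ≥ −gy by the definition of g. If y ≤ 0, then x ≥ −(n−1)y ≥ −gy because the trace is nonnegative. So $F_e\in\Gamma^*$.

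At an interior minimum of $-u-h-\varepsilon|z|^2$ we would have $-Hu\ge Hh+\varepsilon I$. Pairing with $F_e$ gives a contradiction. Let ε → 0. ∎

Call u *normalized* if it is smooth and Γ-subharmonic near $\overline B_{20}$, with w ≥ 1 and a(0,20) ≤ 2. By covering, scaling, mollifying and subtracting 1, Theorem 1 reduces to the estimate
$$|\{w>\lambda\}\cap B_1|\le C\lambda^{-q}\qquad\text{for normalized }u.\tag{2.3}$$

If u is normalized, $x\in B_2$, r ≤ 1 and |y−x| ≤ 2, then
$$w(y)\ge c\,a(x,r)\Big(\frac r{r+|y-x|}\Big)^{\gamma},\qquad\text{and hence}\qquad r^\gamma a(x,r)\le C.\tag{2.4}$$
For |y−x| ≤ r, the first inequality follows from (2.1). For the remaining y, apply Lemma 4 on r < |y−x| < 4 to
$$h=4^{-n}a(x,r)\,r^\gamma\big(|y-x|^{-\gamma}-4^{-\gamma}\big),$$
with e radial. The second inequality follows by averaging the first over B(x,2).

## 3. Reduction to a packing estimate

Consider the following property of Γ.

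**(P)** There is $c_0\in(0,1)$ such that for each $M=2^k\ge16$ there are $r_*\in(0,1/M]$ and $C_M$ with the following property. Let u be normalized and λ > 0. Let $B(x_j,Mr_j)$ be finitely many disjoint balls, with $x_j\in B_2$ and dyadic $r_j\le r_*$, such that
$$a(x_j,r_j)>\lambda,\qquad a(x_j,Mr_j)\le c_0\lambda.\tag{3.1}$$
Then $\sum_jr_j^{2n}\le C_M\lambda^{-q}$.

**Proposition 5.** *Property (P) implies (2.3).*

*Proof.* We use a good-λ argument in the style of Muckenhoupt and Wheeden [MW]. By Harnack's inequality, fix T = T(n) > 1 such that nonnegative harmonic functions on $B_2$ satisfy $h\le(T-1)h(0)$ on $B_1$. Put $c_1=4^{-n}c_0$ and
$$E_\lambda=\{x\in B_2:\ w(x)>\lambda,\ |x|<1+A\lambda^{-1/\gamma}\}.$$
We will choose $M=2^k$, then A, then $\lambda_0$, all large and independent of u.

Let $\lambda\ge\lambda_0$ and $x\in E_{T\lambda}$. Let r ≤ 1 be the largest dyadic radius with a(x,r) > λ. By (2.4), $r\le C\lambda^{-1/\gamma}\le r_*$. In particular a(x,2r) ≤ λ.

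Consider first the points x with $a(x,Mr)\le c_0\lambda$. By Vitali's covering lemma and (P), they have total measure at most $C_M\lambda^{-q}$.

Now suppose $a(x,Mr)>c_0\lambda$. By telescoping, one of the k−2 radii t = 2r, 4r, …, Mr/4 satisfies
$$a(x,2t)-a(x,4t)\le\lambda/(k-2).$$
By (2.2), $\mu(B(x,2t))\le C\lambda t^{2n-2}/k$.

On B(x,2t), write w as a nonnegative harmonic function plus the Green potential of μ. The harmonic part is at most λ at x, so it is at most (T−1)λ on B(x,t). The potential has integral at most $Ct^2\mu(B(x,2t))$. Therefore
$$|\{w>T\lambda\}\cap B(x,t)|\le Ct^{2n}/k,$$
with C independent of k.

By (2.1), $w>c_1\lambda$ on B(x,t). Since $t\le CM\lambda^{-1/\gamma}$, we have $B(x,t)\subset E_{c_1\lambda}$ once A and then $\lambda_0$ are large. Applying Vitali's lemma to the balls B(x,t/5) and combining the two cases gives
$$|E_{T\lambda}|\le\frac Ck|E_{c_1\lambda}|+C_M\lambda^{-q}\qquad(\lambda\ge\lambda_0).$$

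The quantity $\sup_\lambda\lambda^q|E_\lambda|$ is finite because u is smooth. Choose k so that $C(T/c_1)^q/k\le1/2$, and absorb. This bounds the supremum independently of u. ∎

## 4. Proof of Theorem 1(b)

**Lemma 6.** *Suppose γ ≥ n−1. Let $R(z)=\sum_jm_j|z-x_j|^{-2n}$ be a finite sum with $m_j>0$, and let $h=R^{g/n}$. At each point other than the $x_j$ there is an e with $\operatorname{tr}(F_eHh)\ge0$.*

*Proof.* Give the vectors $\xi_j=(z-x_j)/|z-x_j|^2$ the probabilities $m_j|z-x_j|^{-2n}/R$. Let $b=\mathbb E\xi$ and $V=\mathbb E\xi\xi^*-bb^*\ge0$. Direct differentiation gives
$$\begin{aligned}\frac{Hh}{gh}&=(n+1)\,\mathbb E\xi\xi^*-\mathbb E|\xi|^2\,I-(n-g)\,bb^*\\&=(n+1)V+(g+1)bb^*-(\operatorname{tr}V+|b|^2)I.\end{aligned}$$
Choose e with $b\in\mathbb Ce$. The terms containing b cancel when paired with $F_e$. So
$$\frac{\operatorname{tr}(F_eHh)}{gh}\ge\big((n+1)\kappa-(g+1)\big)\operatorname{tr}V=(2\kappa-1)\operatorname{tr}V\ge0.\qquad∎$$

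We verify (P) with $c_0=1/2$ and $r_*=1/M$. Constants may depend on M. Put
$$s_j=Mr_j,\qquad W=\sum_js_j^{2n},\qquad R(z)=\sum_j\Big(\frac{s_j}{|z-x_j|}\Big)^{2n}.$$
By (3.1) and (2.2), $\mu(B(x_j,s_j))\ge c\lambda s_j^{2n-2}$.

Let z lie on the boundary of one of these disjoint balls. Then R(z) ≥ 1, and $|z-x_j|\ge s_j$ for every j. Since w dominates the Green potential of μ in $B_{20}$,
$$w(z)\ge c\lambda\sum_j\Big(\frac{s_j}{|z-x_j|}\Big)^{2n-2}\ge c\lambda R(z)\ge c\lambda R(z)^{g/n}.$$
On $\partial B_{20}$ we have $R^{g/n}\le18^{-\gamma}W^{g/n}$. Lemmas 4 and 6 therefore give
$$w\ge c\lambda\big(R^{g/n}-18^{-\gamma}W^{g/n}\big)\quad\text{on }B_{20}\setminus\bigcup_j\overline B(x_j,s_j).$$
On |z| = 4 we have $R^{g/n}\ge6^{-\gamma}W^{g/n}$. By the minimum principle, $w\ge c\lambda W^{g/n}$ on $B_4$. The normalization now yields $W\le C\lambda^{-n/g}=C\lambda^{-q}$. This proves (P), and hence Theorem 1(b). ∎

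## 5. A drop in averages forces strict admissibility

The next lemma holds for every cone.

**Lemma 7.** *Given M ≥ 2 and δ ∈ (0,1), there are K ≥ max(M,16) and c > 0 with the following property. If v ≤ 0 is Γ-subharmonic on B(x,2Kr) and $a_v(x,Mr)\le(1-\delta)a_v(x,r)$, then*
$$Hv_{Kr}(y)-c\,r^{-2}a_v(x,r)\,I\in\Gamma\qquad\text{for all }y\in B(x,4r).$$

*Proof.* We may assume x = 0, r = 1 and $a_v(0,1)=1$. Suppose the assertion fails with K = k and $c=k^{-2n-1}$ for every large integer k. Then there are functions $v^k$ satisfying the hypotheses, points $y_k\in B_4$, and $F_k\in\Gamma^*$ of trace one, such that
$$\big(\operatorname{tr}(F_kHv^k)*\chi_k\big)(y_k)<k^{-2n-1}.$$
Since χ is bounded below on $B_{3/4}$, the positive measure $\operatorname{tr}(F_kHv^k)$ has mass at most C/k on $B_{k/2}$.

The averages $a_{v^k}(0,R)$ are at most 1 for 1 ≤ R ≤ 2k. After passing to a subsequence, $F_k\to F\ne0$ and $v^k\to v$ in $L^1_{loc}(\mathbb C^n)$. The limit v ≤ 0 is Γ-subharmonic and satisfies $\operatorname{tr}(FHv)=0$. It is nonconstant, because $a_v(0,1)=1$ and $a_v(0,M)\le1-\delta$.

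Let Y be the range of F, and fix t > 0. On every affine plane parallel to Y, the function $v_t\le0$ is harmonic after a linear change of variables. By Liouville's theorem it is constant on each such plane. Hence Y lies in the kernel of $A=Hv_t(z)$ for every z.

Suppose A has a negative eigenvalue, with unit eigenvector e. Then e ⊥ Y. Take a unit vector f ∈ Y, and conjugate A by the unitary map that exchanges e and f and fixes their orthogonal complement. The result $A'\in\Gamma$ has $\operatorname{tr}(FA')<0$, which is impossible.

So $v_t$ is plurisubharmonic and bounded above on ℂⁿ, and is therefore constant. Letting t → 0 shows that v is constant, a contradiction. ∎

## 6. The Hessian mass of a mollification

From now on $\Gamma=\Gamma_{m,\ell}$. We identify Hermitian matrices with real (1,1)-forms. Let $S=\omega^{n-\ell}$, where ω is any smooth Kähler form, and let ‖S‖ be the measure $\beta^\ell\wedge S$. For m-subharmonic functions, S = 1.

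If $\alpha_1,\dots,\alpha_m\in\Gamma$, Gårding's inequality [G] shows that $\alpha_1\wedge\dots\wedge\alpha_m\wedge\beta^{\ell-m}$ is nonnegative on every complex ℓ-plane. Diagonalizing ω then gives
$$\alpha_1\wedge\dots\wedge\alpha_m\wedge\beta^{\ell-m}\wedge S\ge0.\tag{6.1}$$
In particular, this product does not decrease when an element of Γ is added to one of the $\alpha_i$. Put
$$\Theta_{j,r}=(dd^cv_r)^j\wedge\beta^{\ell-j}\wedge S\qquad(0\le j\le m).$$

**Proposition 8.** *For each ε > 0 there is C, independent of ω, such that every Γ-subharmonic v ≤ 0 on B(x,4R) satisfies, for 0 < r ≤ R and 0 ≤ j ≤ m,*
$$\Theta_{j,r}(B(x,R))\le C\Big(\frac Rr\Big)^{\varepsilon}\Big(\frac{a_v(x,4R)}{R^2}\Big)^j\|S\|(B(x,4R)).\tag{6.2}$$

This is a Chern–Levine–Nirenberg inequality with $L^1$ norms in place of sup norms. For ℓ = n, a related estimate with a logarithmic loss is proved by a different method in [PSWZ, Proposition 3.2].

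*Proof.* We use induction on j. The case j = 0 is trivial. Let j ≥ 1, and assume (6.2) for j−1 and every positive exponent.

The pointwise bound on $D^2v_r$ gives (6.2) for j with exponent j(2n+2) in place of ε. We claim that if (6.2) holds for j with an exponent b > 0, then it holds with exponent $\max(b-2,0)+3\varepsilon$ for every ε > 0. Iterating this claim proves the proposition.

Normalize x = 0, R = 1, $a_v(0,4)=1$ and $\|S\|(B_4)=1$, and write $a=a_v$. Take K from Lemma 7 with M = 2 and $1-\delta=2^{-\varepsilon}$, and put $t_0=1/(8K)$. We may assume $r\le t_0$.

Let $0\le\eta\in C_c^\infty(B_2)$ equal 1 on $B_1$. Integrate by parts in $\int\eta\,d\Theta_{j,r}$, and use (6.1) together with $C\beta\pm dd^c\eta\ge0$. This gives
$$\Theta_{j,r}(B_1)\le C\int_{B_2}a(y,r)\,d\Theta_{j-1,r}(y).$$

For $y\in B_2$, let t(y) be the least maximizer of $t^\varepsilon a(y,t)$ over $t\in\{r,2r,4r,\dots\}\cap(0,1]$. Then
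$$a(y,r)\le r^{-\varepsilon}a(y,t(y)).$$
Where $t(y)>t_0$ we have $a(y,t(y))\le C$. Cover $B_2$ by balls of radius 1/4 and use the induction hypothesis. These points then contribute at most $Cr^{-2\varepsilon}$ to the integral.

Now fix $t\le t_0$. Choose a maximal t-separated set $\{y_i\}$ in $X_t=\{y:t(y)=t\}$, and put $\lambda_i=a(y_i,t)$. Because t is a maximizer, $a(y_i,2t)\le2^{-\varepsilon}\lambda_i$. Lemma 7 and (6.1) give
$$(\lambda_i/t^2)^j\,\|S\|(B(y_i,4t))\le C\,\Theta_{j,Kt}(B(y_i,4t)).$$
By (2.1), $a(y,t)\le4^n\lambda_i$ on $B(y_i,t)$. These balls cover $X_t$, and the balls $B(y_i,4t)$ have bounded overlap. Applying the induction hypothesis on each $B(y_i,t)$, we get
$$\begin{aligned}\int_{X_t}a(y,r)\,d\Theta_{j-1,r}&\le Cr^{-2\varepsilon}\sum_i\lambda_i\,(\lambda_i/t^2)^{j-1}\|S\|(B(y_i,4t))\\&\le Cr^{-2\varepsilon}t^2\,\Theta_{j,Kt}(B_3)\\&\le Cr^{-2\varepsilon}t^{2-b}.\end{aligned}$$
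The last step uses (6.2) with exponent b on balls of radius 1/4 covering $B_3$.

Summing over the O(log(1/r)) values of t gives
$$\int_{B_2}a(y,r)\,d\Theta_{j-1,r}(y)\le Cr^{-\max(b-2,0)-3\varepsilon}.\tag{6.3}$$
This proves the claim. ∎

## 7. Lipschitz truncation

The gradient estimates for Green functions of Guan [Gu], Gao, Ma and Zhang [GMZ] and Li [Li, §4.3] rest on a maximum principle for a weighted gradient. For γ > 0 the quantity is $|\nabla(-u)^{-1/\gamma}|$. We turn that estimate for smooth solutions into an operation on arbitrary subsolutions. The next lemma is a version of the algebraic inequality behind those estimates.

**Lemma 9.** *For each G ∈ ∂Γ there is $F\in\Gamma^*$ of trace one such that $\operatorname{tr}(FG)=0$ and*
$$\operatorname{tr}(FG^2)\ge(1+1/g)\operatorname{tr}(FGP_eG)\qquad\text{for every unit vector }e.$$

*Proof.* Diagonalize G, with eigenvalues $\lambda_1\le\dots\le\lambda_n$. Put $\lambda'=(\lambda_1,\dots,\lambda_\ell)$, so that $\sigma_m(\lambda')=0$. It suffices to find a nonzero diagonal $F\in\Gamma^*$ with
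$$\sum_jF_j\lambda_j=0,\qquad\sum_jF_j\lambda_j^2\ge(1+1/g)F_i\lambda_i^2\quad\text{for all }i.$$
Take $F_j=\sigma_{m-1}(\lambda'|j)$ for j ≤ ℓ, where the bar means that the j-th entry is omitted. Take $F_j=0$ for j > ℓ. Gårding's inequality gives $F\in\Gamma^*$. Since $\sigma_m(\lambda')=0$,
$$\sum_jF_j\lambda_j=0,\qquad\sum_jF_j\lambda_j^2=-(m+1)\sigma_{m+1}(\lambda').$$

Fix i with $F_i>0$; for other i there is nothing to prove. Write $s_k=\sigma_k(\lambda'|i)$. Then $s_m=-\lambda_iF_i$ and $\sigma_{m+1}(\lambda')=s_{m+1}-F_i\lambda_i^2$. Newton's inequality in ℓ−1 variables gives
$$s_{m+1}\le\frac{m(\ell-1-m)}{(m+1)(\ell-m)}\,\frac{s_m^2}{s_{m-1}},\qquad\text{where}\quad\frac{s_m^2}{s_{m-1}}=F_i\lambda_i^2.$$
Hence $\sum_jF_j\lambda_j^2\ge\big(1+\frac m{\ell-m}\big)F_i\lambda_i^2$, as required.

It remains to treat the case in which this F is zero. Then $\sigma_{m-1}(\lambda')=\sigma_m(\lambda')=0$. The polynomial $\prod_{j\le\ell}(t+\lambda_j)$ has only real roots, so all the later $\sigma_k(\lambda')$ vanish too. Thus every $\sigma_k(\lambda')$ is nonnegative, and λ′ has nonnegative entries, at most m−2 of them nonzero. Take instead the projection onto the first ℓ−m+1 eigenvectors. It satisfies FG = 0. It lies in $\Gamma^*$ because it is the matrix constructed above for the vector (0,…,0,1,…,1) with m−1 ones. ∎

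**Proposition 10.** *Let u be normalized, $\rho=(-u)^{-1/\gamma}$ and L ≥ 1. Put*
$$\tilde\rho(x)=\max_{y\in\overline B_{20}}\big(\rho(y)-L|x-y|\big),\qquad\tilde u=-\tilde\rho^{-\gamma}.$$
*On $B_{19}$, the function $\tilde u$ is locally semiconvex and Γ-subharmonic. It satisfies $u\le\tilde u<0$, and $|\nabla\tilde u|\le\gamma L|\tilde u|^{1+1/\gamma}$ almost everywhere.*

*Proof.* The inequalities hold because $\tilde\rho\ge\rho$ and $\tilde\rho$ is L-Lipschitz. Since 0 < ρ ≤ 1 ≤ L, every maximizer satisfies |x−y| < 1. So on $B_{19}$,
$$\tilde\rho(x)=\max_{|\zeta|\le1}\big(\rho(x+\zeta)-L|\zeta|\big).$$
Thus $\tilde\rho$, and with it $\tilde u$, is locally semiconvex. It remains to show that $H\tilde u(x)\in\Gamma$ at each point x where $\tilde\rho$ is twice differentiable. Dividing ρ by L, we may take L = 1.

Let y be a maximizer. If y = x, then $\tilde u-u$ has a minimum at x, and we are done. Otherwise put τ = |y−x|, e = (y−x)/τ and $\rho_0=\rho(y)$. Then
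$$\nabla\rho(y)=\nabla\tilde\rho(x)=e,\qquad\tilde\rho(x)=\rho_0-\tau>0.$$

*Step 1: a path between the two Hessians.* Let $D=D^2\rho(y)$ and $\tilde D=D^2\tilde\rho(x)$. Let Π be the real orthogonal projection onto $e^\perp$. Expanding
$$\tilde\rho(x+\xi)\ge\rho(y+\eta)-|\tau e+\eta-\xi|$$
to second order gives
$$\tilde D(\xi,\xi)\ge D(\eta,\eta)-|\Pi(\eta-\xi)|^2/\tau\qquad\text{for all }\xi,\eta.\tag{7.1}$$
In particular $D_0(\xi,\xi)=\sup_{t\in\mathbb R}D(\xi+te,\xi+te)$ is finite. It is a quadratic form with $D_0\ge D$ and $D_0e=0$. Taking the supremum over η in (7.1) shows that $\tau D_0<I$ and $\tilde D\ge D_0(I-\tau D_0)^{-1}$.

For 0 ≤ s ≤ τ define
$$A_s=(\rho_0-s)D_0(I-sD_0)^{-1},\qquad G_s=\big(A_s-(\gamma+1)\,e\otimes e\big)^h.$$
Then $A_se=0$ and $(\rho_0-s)A_s'=A_s^2-A_s$. We have
$$D^2(-\rho^{-\gamma})=\gamma\rho^{-\gamma-2}\big(\rho D^2\rho-(\gamma+1)\nabla\rho\otimes\nabla\rho\big).$$
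Applied at y, this shows $G_0\in\Gamma$. Applied to $\tilde\rho$ at x, it shows that it suffices to prove $G_\tau\in\Gamma$.

*Step 2: a differential inequality.* Drop the subscript s, and write $P=P_e$. Put $B=A+e\otimes e$. Then
$$Be=e,\qquad B^2-B=A^2-A,\qquad B^h=G+(g+1)P.$$
The symmetric operator $Z=B-B^h$ anticommutes with J. So $(B^2)^h=(B^h)^2+Z^2$. Also $Ze=-(G+g)e$, and therefore
$$Z^2\ge ZPZ=(G+g)P(G+g).$$
Define $Q(G)=G^2-G-(1+1/g)GPG$. Expanding, we obtain
$$\begin{aligned}(\rho_0-s)G'&\ge\big(G+(g+1)P\big)^2-G-(g+1)P+(G+g)P(G+g)\\&=Q(G)+(2+1/g)(G+g)P(G+g)\\&\ge Q(G).\end{aligned}$$

*Step 3: the path stays in Γ.* The function
$$f(s)=\min\{\operatorname{tr}(FG_s):F\in\Gamma^*,\ \operatorname{tr}F=1\}$$
is Lipschitz, and f(0) ≥ 0. At a point where f is differentiable, apply Lemma 9 to $\hat G=G_s-f(s)I\in\partial\Gamma$. The resulting F attains the minimum defining f(s), so $f'(s)=\operatorname{tr}(FG_s')$. It also satisfies $\operatorname{tr}(FQ(\hat G))\ge0$. Hence
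$$(\rho_0-s)f'(s)\ge\operatorname{tr}(FQ(G_s))\ge-C|f(s)|,$$
where C depends on the path but not on s. Gronwall's inequality gives f(τ) ≥ 0. That is, $G_\tau\in\Gamma$. ∎

## 8. Proof of Theorem 1(a)

The essential feature of the following count is that r enters only through $\lambda r^\gamma$.

**Proposition 11.** *There is $c_0\in(0,1)$ such that for each M ≥ 2 and s > nm/ℓ there are $r_*\in(0,1/M]$ and C with the following property. Let u be normalized and $r\le r_*$. Let $B(x_j,r)$, 1 ≤ j ≤ N, be disjoint balls with $x_j\in B_2$, $a(x_j,r)>\lambda$ and $a(x_j,Mr)\le c_0\lambda$. Then*
$$N\le C(\lambda r^\gamma)^{-s}.$$

*Proof.* Assume N ≥ 1. Put $\nu=\lambda r^\gamma$ and $U=\bigcup_jB(x_j,r)$. By (2.4), ν ≤ C.

*Step 1: truncation.* By (2.4) there is $C_1\ge1$, depending only on n and γ, such that $L=C_1\nu^{-1/\gamma}\ge1$ and
$$\rho(y)\le L\,(r+|y-x_j|)\qquad\text{whenever }|y-x_j|\le2.$$
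Apply Proposition 10 with this L. The triangle inequality gives $\tilde\rho\le2Lr$ on U. Thus $\tilde u\le-2c_0\lambda$ on U, where we define
$$c_0=\tfrac12(2C_1)^{-\gamma}.$$
This constant does not depend on M.

The function
$$\psi=-2^g\nu\sum_j(r^2+|z-x_j|^2)^{-g}$$
is smooth and satisfies ψ ≤ −λ on U. It is Γ-subharmonic, because the Hessian of each term is a positive multiple of some $I-t(g+1)P_e$ with 0 ≤ t ≤ 1.

Put $v=\max(\tilde u,\psi)$. Then v is Γ-subharmonic on $B_{19}$, u ≤ v < 0, and $v\le-2c_0\lambda$ on U. On the annulus 4 < |z| < 9 we have $|\psi|+|\nabla\psi|\le CN$. So there |v| ≤ CN, and Proposition 10 gives $|\nabla v|\le C(N+LN^{1+1/\gamma})$ almost everywhere. With Λ = 4 + N/ν and b = 1 + 1/γ, we obtain
$$|v|+|\nabla v|\le C\Lambda^b\qquad\text{on }4<|z|<9.\tag{8.1}$$

*Step 2: a lower bound for the mass.* We have
$$a_v(x_j,Mr)\le c_0\lambda\le\tfrac12a_v(x_j,r).$$
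Take K from Lemma 7 with δ = 1/2, and put $r_*=1/(4K)$. Then $Hv_{Kr}-c\lambda r^{-2}I\in\Gamma$ on U.

We choose S by Demailly's mass concentration method [D]. View ℂⁿ inside $\mathbb P^n$. By Yau's theorem [Y], every smooth positive volume form on $\mathbb P^n$ with the same total mass as $\omega_{FS}^n$ equals $\omega^n$ for a Kähler form ω cohomologous to $\omega_{FS}$. We may therefore arrange that $\omega^n\ge c\,(Nr^{2n})^{-1}\beta^n$ on U. Let $S=\omega^{n-\ell}$. The cohomology class of ω and Maclaurin's inequality give, respectively,
$$\|S\|(B_{19})\le C,\qquad\|S\|(U)\ge c\,(Nr^{2n})^{\ell/n}.$$

Fix $0\le\eta\in C_c^\infty(B_7)$ equal to 1 on $B_6$, and put
$$\mathcal I(t)=\int\eta\,(dd^cv_t)^m\wedge\beta^{\ell-m}\wedge S.$$
Since mγ = 2(ℓ−m), inequality (6.1) gives
$$\mathcal I(Kr)\ge c\,(\lambda r^{-2})^m(Nr^{2n})^{\ell/n}=c\,\nu^mN^{\ell/n}.\tag{8.2}$$

*Step 3: an upper bound independent of r.* Since u ≤ v < 0, Proposition 8 gives $\mathcal I(t)\le C_\varepsilon t^{-\varepsilon}$ for 0 < t ≤ 1/4. Put $t=\Lambda^{-bm}\le1/4$. If Kr ≥ t, we get at once
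$$\mathcal I(Kr)\le C_\varepsilon\Lambda^{bm\varepsilon}.\tag{8.3}$$

If Kr < t, integration by parts gives
$$\mathcal I(Kr)-\mathcal I(t)=\sum_{i=0}^{m-1}\int(v_{Kr}-v_t)\,dd^c\eta\wedge(dd^cv_{Kr})^i\wedge(dd^cv_t)^{m-1-i}\wedge\beta^{\ell-m}\wedge S.$$
The integrands are supported in 6 ≤ |z| ≤ 7. There $|v_{Kr}-v_t|\le Ct\Lambda^b$, by (8.1). By (6.1), we may bound the absolute value by replacing $dd^c\eta$ with Cβ on this annulus.

Now remove the remaining m−1 factors one at a time. To do so, integrate by parts against nested cutoff functions supported in 5 < |z| < 8. By (6.1) and (8.1), each step costs a factor $C\Lambda^b$. Thus
$$|\mathcal I(Kr)-\mathcal I(t)|\le Ct\Lambda^{bm}=C,$$
and (8.3) holds in this case too.

Since ν ≤ C, we have Λ ≤ CN/ν. Combining (8.2) and (8.3) and renaming ε, we obtain
$$\nu^mN^{\ell/n}\le C_\varepsilon(N/\nu)^\varepsilon\qquad\text{for every }\varepsilon>0.$$
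For ε small enough this gives $N\le C\nu^{-s}$. ∎

To verify (P), fix s with
$$\frac{nm}{\ell}<s<q=\frac{nm}{\ell-m}.$$
Let N(r) be the number of indices j with $r_j=r$. By (2.4), N(r) = 0 unless $\lambda r^\gamma\le C$. Since $r^{2n}=\lambda^{-q}(\lambda r^\gamma)^q$, Proposition 11 gives
$$\sum_jr_j^{2n}\le C\lambda^{-q}\sum_{\substack{r\text{ dyadic}\\ \lambda r^\gamma\le C}}(\lambda r^\gamma)^{q-s}\le C\lambda^{-q}.$$
Proposition 5 completes the proof of Theorem 1. ∎

## 9. Proofs of the corollaries

*Proof of Corollary 2.* Both sides scale in the same way under dilations, so assume $\Omega\subset B_1$. We may take E compact. By restriction of competitors, $\operatorname{Cap}_m(E,B_2)\le\operatorname{Cap}_m(E,\Omega)$.

Let h be the regularized relative extremal function of E in $B_2$. We use its standard properties (see [Lu]). It is m-subharmonic with −1 ≤ h ≤ 0, equals −1 almost everywhere on E, and tends to 0 at $\partial B_2$. Its total Hessian mass is $\operatorname{Cap}_m(E,B_2)$. The usual m-fold integration by parts against $|z|^2-4$ gives
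$$\int_{B_2}(-h)^m\beta^n\le m!\,4^m\int_{B_2}(dd^ch)^m\wedge\beta^{n-m}.$$
Hence $\|h\|_{L^1(B_2)}\le C\operatorname{Cap}_m(E,\Omega)^{1/m}$. Apply Theorem 1 to h with t = 1/2. ∎

*Proof of Corollary 3.* It suffices to treat an integrable 2-subharmonic u ≤ 0 on $B_4$. By Theorem 1, $u\in L^2_{loc}$. By Proposition 8, inequality (6.3) holds for every b > 0. Taking j = 2, ℓ = n and S = 1 gives
$$\int_{B_2}(-u_r)\,\Delta u_r\le C_\varepsilon r^{-\varepsilon}.$$
Let $\eta\in C_c^\infty(B_2)$ equal 1 on $B_1$. Integration by parts gives
$$\int\eta^2|\nabla u_r|^2\le2\int\eta^2(-u_r)\Delta u_r+4\int u_r^2|\nabla\eta|^2\le C_\varepsilon r^{-\varepsilon}.$$

The function $\chi-\chi_2$ is radial with integral zero, so it equals Δφ for some $\varphi\in C_c^\infty$. Hence $u_r-u_{2r}=r^2\varphi_r*\Delta u$, where $\varphi_r=r^{-2n}\varphi(\cdot/r)$. It follows that $\|\nabla(u_r-u_{2r})\|_{L^1(B_1)}\le Cr$.

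Interpolating between the $L^1$ and $L^2$ bounds gives, for each 1 ≤ p < 2, some δ > 0 with
$$\|\nabla(u_r-u_{2r})\|_{L^p(B_1)}\le Cr^\delta.$$
Summing over dyadic r proves the corollary. ∎
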